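\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem*{Rels}{Related Works}
\newtheorem*{Out}{Outline of the paper}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
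\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\vect}{vect}

\newcommand{\Knum}{K_{\mathrm{num}}}
\newcommand{\CB}{\mathbb{C}}
\newcommand{\RB}{\mathbb{R}}
\newcommand{\QB}{\mathbb{Q}}
\newcommand{\PB}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DC}{\mathcal{D}}
\newcommand{\GC}{\mathcal{G}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\PC}{\mathcal{P}}
\newcommand{\QC}{\mathcal{Q}}
\newcommand{\At}{\widetilde{\mathcal{A}}}
\newcommand{\Ab}{\overline{\mathcal{A}}}
\newcommand{\Db}{\overline{\mathcal{D}}}

\title[Stability conditions on Calabi--Yau varieties]{Geometricity up to retracts and unique continuation for stability conditions on Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bridgeland stability condition, Calabi--Yau variety, Fourier--Mukai functor, decomposition of the diagonal, noetherian heart, boundedness.}
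\subjclass[2020]{14F08 (primary), 14J32, 14D20, 18G80 (secondary).}

\begin{document}

\begin{abstract}
The stability manifold of a Calabi--Yau variety $X$ can have infinitely many connected components.
We prove structure theorems that hold on all of them, in every dimension.
For any stability condition and any rational phase, a Fourier--Mukai functor that is invertible up to retracts sends a dense set of skyscraper sheaves to semistable objects of that phase.
The quotient of $D^b(X)$ by the semistable objects of that phase is the derived category of a division ring.
For arbitrary central charges, the semistable objects with phases in any open interval generate $D^b(X)$, and together with the central charge they determine the stability condition.
On threefolds, this reduces the boundedness of semistable objects to a bound on $\Ext^1(E,E)$ for stable $E$.

The proof filters the diagonal in a constant family of hearts and selects a graded piece that acts nontrivially on the holomorphic volume form.
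\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}\label{sec:intro}

Throughout, $X$ is a connected smooth projective variety over $\CB$ of dimension $n\geq1$ with $\omega_X\cong\OC_X$.
We call such an $X$ a \emph{Calabi--Yau variety}, so that abelian and hyperk\"ahler varieties are included.
Let $\Stab(X)$ be Bridgeland's manifold \cite{Bri07} of stability conditions on $D^b(X)$ that have the support property on $\Knum(X)$.

This manifold is nonempty and has a distinguished connected component, on which semistable objects have proper moduli spaces \cite{Li26,LLL26,Che26}.
It need not be connected.
Nordskova \cite{Nor26} and Ouchi--Yoshida \cite{OY26} found infinitely many components for quintic threefolds, and the latter paper treats many other Calabi--Yau varieties.
A statement about all stability conditions can therefore no longer be approached only by wall-crossing from large volume.

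The new components are translates of the distinguished one by autoequivalences.
This suggests asking whether every component comes from geometry.
For K3 surfaces the answer is yes.
Ouchi \cite{Ouc26} shows that a generic stability condition in any component has a two-dimensional family of stable objects whose Fourier--Mukai functor is an equivalence, and he deduces that $\Aut D^b(X)$ acts transitively on the components.
The family is found among the stable factors of skyscraper sheaves, which are controlled by Mukai's lemma \cite{HMS08}.
That lemma is special to dimension two.

We show that in every dimension the holomorphic volume form produces a family of the right size.
Its Fourier--Mukai functor need not be an equivalence, but it is invertible up to retracts.
This already imposes strong restrictions on an arbitrary stability condition.

\subsection{Results}

For $\sigma=(Z,\PC)\in\Stab(X)$ and $\phi\in\RB$, put
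\[
\theta_\phi\coloneqq\Im\bigl(e^{-\sqrt{-1}\pi(\phi-1)}Z\bigr)\colon K_0(X)\longrightarrow\RB .
\]
We call $\phi$ a \emph{rational phase} of $\sigma$ if the image of $\theta_\phi$ is discrete.
The stability conditions whose central charge takes values in $\QB+\sqrt{-1}\QB$ are dense in every component, and each of them has a dense set of rational phases.
We do not assume that any semistable object of phase $\phi$ exists.

\begin{introthm}[See Theorem~\ref{thm:retract}]\label{introthm:retract}
Let $\phi$ be a rational phase of $\sigma\in\Stab(X)$.
There is a Fourier--Mukai functor $\Phi\colon D^b(X)\to D^b(X)$, with right adjoint $\Phi^R$, such that:
\begin{enumerate}
\item the identity functor is a direct summand of both $\Phi^R\circ\Phi$ and $\Phi\circ\Phi^R$;
\item $\Phi(\OC_x)$ is $\sigma$-semistable of phase $\phi$ for a Zariski dense set of points $x\in X$.
\end{enumerate}
In particular, $T_xX\to\Ext^1(\Phi(\OC_x),\Phi(\OC_x))$ is injective for every $x\in X$.
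\end{introthm}

The same construction shows that the objects of a single phase account for almost all of the category.
For a division ring $Q$, let $\vect Q$ be the category of finite-dimensional right $Q$-vector spaces.

\begin{introthm}[See Theorems~\ref{thm:generic point} and~\ref{thm:derived quotient}]\label{introthm:generic}
Let $\phi$ be a rational phase of $\sigma=(Z,\PC)\in\Stab(X)$.
\begin{enumerate}
\item There is a division ring $Q$ with
\[
\PC((\phi-1,\phi])/\PC(\phi)\simeq\vect Q
\quad\text{and}\quad
D^b(X)/\langle\PC(\phi)\rangle\simeq D^b(\vect Q).
\]
\item Every class $\alpha\in K_0(X)$ with $\theta_\phi(\alpha)=0$ has the form $[E]-[F]$ with $E,F\in\PC(\phi)$.
\end{enumerate}
\end{introthm}

Thus the heart resembles the category of coherent sheaves on an integral curve.
The objects of phase $\phi$ play the part of the torsion sheaves, and $Q$ that of the function field.
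Assertion (2) concerns the full Grothendieck group, with integer coefficients.
Numerically, it says that the charges of the stable objects of phase $\phi$ generate the whole lattice allowed by the central charge.
It also gives semistable objects in all classes of a translated cone of full dimension in this lattice (Corollary~\ref{cor:nonempty}).

The next theorem needs no rationality assumption.

\begin{introthm}[See Theorem~\ref{thm:interval}]\label{introthm:interval}
Let $\sigma=(Z,\PC)\in\Stab(X)$, and let $I\subset\RB$ be a nonempty open interval.
\begin{enumerate}
\item The $\sigma$-stable objects with phases in $I$ generate $D^b(X)$ by shifts and cones.
\item If $\tau=(Z,\QC)\in\Stab(X)$ has the same central charge and $\PC(\phi)\subset\QC(\phi)$ for all $\phi\in I$, then $\tau=\sigma$.
\end{enumerate}
\end{introthm}

In \cite{OY26}, one central charge on a general quintic threefold is lifted to infinitely many components.
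By Theorem~\ref{introthm:interval}, any two of these lifts differ on every interval of phases, however short.

Finally, we consider the boundedness of semistable objects, a problem posed in \cite[Section~6.1]{AP06}.
It is the main technical step in \cite{Ouc26}, and on a threefold it is needed to define Donaldson--Thomas invariants in an arbitrary component.

\begin{introthm}[See Theorem~\ref{thm:bounded}]\label{introthm:bounded}
Let $n=3$, and let $\sigma\in\Stab(X)$ have central charge with values in $\QB+\sqrt{-1}\QB$.
Suppose that for each numerical class, $\dim\Ext^1(E,E)$ is bounded on the $\sigma$-stable objects $E$ of that class.
Then for every $\tau$ in the component of $\sigma$, every $G\in D^b(X)$, and every $R>0$, the number $\dim\Hom(G,E)$ is bounded on the objects $E$ with $m_\tau(E)\leq R$.
\end{introthm}

The conclusion is the estimate that is used in \cite[Section~3.2]{Ouc26}, through results of Halpern-Leistner--Robotis \cite{HLR25}, to obtain moduli stacks of finite type with proper good moduli spaces.

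\begin{rem}
These results stop short of a full analogue of \cite{Ouc26}.
We do not decide whether $\Aut D^b(X)$ acts transitively on the components of $\Stab(X)$ for $n\geq3$.
Nor do we know whether the hypothesis on $\Ext^1$ in Theorem~\ref{introthm:bounded} always holds.
Theorems~\ref{introthm:retract}--\ref{introthm:interval} are unconditional.
At a prescribed phase, the functor in Theorem~\ref{introthm:retract} cannot always be chosen to be an equivalence, even on a K3 surface (Remark~\ref{rem:sharp}).
\end{rem}

\begin{Rels}
Besides \cite{Ouc26}, results on all components are available for varieties with finite Albanese morphism, where skyscraper sheaves are always stable \cite{FLZ22}.
The density of the set of phases was studied by Dimitrov--Haiden--Katzarkov--Kontsevich \cite{DHKK14}, mainly for quivers.
Theorem~\ref{introthm:interval}(1) is a strong form of density.

Testing a decomposition of the diagonal against holomorphic forms is the method of Bloch--Srinivas \cite{BS83}.
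In the context of stability conditions, Ouchi \cite[Proposition~4.2]{Ouc26} uses Mumford's theorem on zero-cycles to find a nonrigid stable factor of a skyscraper sheaf.
This is the closest precedent for Theorem~\ref{introthm:retract}.
Lemma~\ref{lem:splitting} is a version of a known principle, which underlies the generation criteria of Abouzaid \cite{Abo10}, Perutz--Sheridan \cite{PS15}, and Ganatra \cite{Gan16}: a functor to a Calabi--Yau category generates it if the image in Hochschild homology contains the volume form.
Our contribution is to combine this principle with noetherian induction in the hearts of Abramovich--Polishchuk \cite{AP06}.
Lemma~\ref{lem:short range} is an adaptation of \cite[Lemmas~3.5--3.7]{Ouc26}, and we refer to that paper for the origin of the argument.
\end{Rels}

\begin{Out}
Section~\ref{sec:prelim} collects the facts that we need about stability conditions and constant families of hearts.
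Section~\ref{sec:devissage} carries out the d\'evissage of the diagonal for an arbitrary noetherian heart.
In Section~\ref{sec:rational}, we apply it at a rational phase and prove Theorems~\ref{introthm:retract} and~\ref{introthm:generic}.
Theorem~\ref{introthm:interval} is proved in Section~\ref{sec:interval}, and Theorem~\ref{introthm:bounded} in Section~\ref{sec:bounded}.
\end{Out}

\section{Preliminaries}\label{sec:prelim}

\subsection{Stability conditions}

We follow \cite{Bri07}.
For a slicing $\PC$ and an interval $J$, the category $\PC(J)$ is the extension closure of the $\PC(\phi)$ with $\phi\in J$.
Semistable objects are nonzero by convention.
The mass $m_\sigma(E)$ is the sum of $|Z|$ over the Harder--Narasimhan factors of $E$.
We write $\hom$ and $\ext^i$ for the dimensions of $\Hom$ and $\Ext^i$.

The support property says that $\|[E]\|\leq C|Z(E)|$ for all semistable $E$, where $\|\cdot\|$ is a norm on $\Knum(X)_\RB$ and $C$ is a constant.
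Hence, for each $R>0$, the semistable objects with $|Z(E)|\leq R$ lie in finitely many numerical classes.
In particular, $|Z|$ has a positive lower bound on semistable objects, and each abelian category $\PC(\phi)$ has finite length.

The distance between two slicings is
\begin{equation}\label{eq:distance}
d(\PC,\QC)=\inf\{\epsilon\geq0\mid\PC(\phi)\subset\QC([\phi-\epsilon,\phi+\epsilon])\text{ for all }\phi\in\RB\}.
\end{equation}
It is symmetric in $\PC$ and $\QC$ by \cite[Lemma~6.1]{Bri07}.

\begin{thm}[{\cite[Theorem~1.2, Lemma~6.4, and Proposition~8.1]{Bri07}}]\label{thm:Bridgeland}
Let $\sigma=(Z,\PC)\in\Stab(X)$.
\begin{enumerate}
\item For every $\delta>0$, there is $(Z',\PC')\in\Stab(X)$ such that $d(\PC,\PC')<\delta$ and $Z'$ takes values in $\QB+\sqrt{-1}\QB$.
\item If $(Z,\QC)\in\Stab(X)$ and $d(\PC,\QC)<1$, then $\QC=\PC$.
\item If $\tau$ lies in the component of $\sigma$, then $m_\sigma\leq C m_\tau$ for a constant $C$.
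\end{enumerate}
\end{thm}

\subsection{Constant families of hearts}

Fix an ample line bundle $L$ on $X$, and let $p_1,p_2\colon X\times X\to X$ be the projections.
All functors are derived.
A kernel $\KC\in D^b(X\times X)$ defines the functor
\[
\Phi_\KC(E)\coloneqq p_{2*}(p_1^*E\otimes\KC).
\]
Its fiber at a closed point $x$ is $\KC_x\coloneqq\Phi_\KC(\OC_x)$.
For $G\in D^b(X)$ and $k,m\in\ZZ$, we have
\begin{align}
\Phi_{L^k\boxtimes G}(L^m)&\cong\mathbf{R}\Gamma(X,L^{k+m})\otimes G,\label{eq:product kernel}\\
\Hom(L^{-m}\boxtimes G,\KC)&\cong\Hom(G,\Phi_\KC(L^m)).\label{eq:adjunction}
\end{align}

\begin{thm}[{\cite[Theorem~2.6.1 and Proposition~3.5.3]{AP06}}]\label{thm:AP}
Let $\AC$ be the heart of a bounded t-structure on $D^b(X)$, and assume that $\AC$ is noetherian.
Put
\[
\At\coloneqq\{\KC\in D^b(X\times X)\mid\Phi_\KC(L^m)\in\AC\text{ for all }m\gg0\}.
\]
\begin{enumerate}
\item $\At$ is the heart of a bounded t-structure on $D^b(X\times X)$, and it is noetherian.
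\item For $\KC\in\At$, the set of points $x\in X$ with $\KC_x\in\AC$ is Zariski dense.
\end{enumerate}
\end{thm}

By \eqref{eq:product kernel} and Serre vanishing, $G\mapsto L^k\boxtimes G$ is an exact functor $\AC\to\At$.
A short exact sequence in $\At$, evaluated on $L^m$ for $m\gg0$, gives a short exact sequence in $\AC$.

The following two standard lemmas allow us to pass from the line bundles $L^m$ to arbitrary objects.

\begin{lem}\label{lem:resolution}
Let $E\in D^b(X)$ and $m_0\in\ZZ$.
Then $E$ is a direct summand in $D^b(X)$ of a bounded complex $C^\bullet$ whose terms are finite direct sums of line bundles $L^m$ with $m\geq m_0$.
If $E=\OC_x$, we may take $C^i=0$ for $i>0$.
\end{lem}

\begin{proof}
Represent $E^\vee$ by a bounded above complex $V^\bullet$ of finite direct sums of line bundles $L^{-m}$ with $m\geq m_0$.
For large $N$, the brutal truncation fits into a triangle
\[
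V^{\geq-N}\longrightarrow E^\vee\longrightarrow F[N+1]
\]
with $F$ a coherent sheaf.
Since $X$ is smooth, the second map vanishes when $N$ is large enough.
Thus $E^\vee$ is a summand of $V^{\geq-N}$, and we dualize.

For $\OC_x$, apply the same truncation to a resolution of $\OC_x$ in degrees $\leq0$ by sums of powers of $L$.
Then tensor by a high power of $L$, which does not change $\OC_x$.
\end{proof}

\begin{lem}\label{lem:convolution}
Let $\AC$ be the heart of a bounded t-structure on $D^b(X)$, let $\Phi$ be an exact endofunctor, and let $C^\bullet$ be a bounded complex of sheaves with $\Phi(C^i)\in\AC$ for all $i$.
Then $H^i_\AC(\Phi(C^\bullet))$ is a subquotient of $\Phi(C^i)$.
\end{lem}

\begin{proof}
The objects $Y_i\coloneqq\Phi(C^{\geq i})$ fit into triangles
\begin{equation}\label{eq:postnikov}
\Phi(C^i)[-i-1]\longrightarrow Y_{i+1}\longrightarrow Y_i\longrightarrow\Phi(C^i)[-i].
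\end{equation}
Hence $Y_i$ has $\AC$-cohomology in degrees $\geq i$, and $H^i_\AC(Y_i)$ is a subobject of $\Phi(C^i)$.
The object $H^i_\AC(\Phi(C^\bullet))\cong H^i_\AC(Y_{i-1})$ is a quotient of $H^i_\AC(Y_i)$.
\end{proof}

\section{D\'evissage of the diagonal}\label{sec:devissage}

\subsection{The action on the volume form}

Let $\Omega$ be a generator of $H^{n,0}(X)$.
A kernel $\KC$ acts on $H^*(X,\CB)$ by
\[
\Phi^H_\KC(a)=p_{2*}\Bigl(\ch(\KC)\sqrt{\td(X\times X)}\cdot p_1^*a\Bigr).
\]
This action preserves $\bigoplus_{p-q=n}H^{p,q}(X)=\CB\Omega$.

\begin{dfn}
We define $\lambda(\KC)\in\CB$ by $\Phi^H_\KC(\Omega)=\lambda(\KC)\Omega$.
\end{dfn}

The function $\lambda$ is additive in exact triangles, and $\lambda(\OC_\Delta)=1$.
Both $\Omega$ and $\overline\Omega$ are annihilated by classes of type $(p,p)$ with $p>0$.
Therefore
\begin{equation}\label{eq:lambda}
\lambda(\KC)\int_X\Omega\wedge\overline\Omega
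=\int_{X\times X}\ch_n(\KC)\wedge p_1^*\Omega\wedge p_2^*\overline\Omega .
\end{equation}
Since $n\geq1$, it follows that $\lambda(F\boxtimes G)=0$ for all $F,G\in D^b(X)$.

Let $s$ be the involution of $X\times X$ that exchanges the factors.
Since $\omega_X$ is trivial, the right adjoint of $\Phi_\KC$ has kernel $\KC_R\coloneqq s^*\KC^\vee[n]$, and $(\KC_R)_R\cong\KC$.

\begin{lem}\label{lem:splitting}
If $\lambda(\KC)\neq0$, then the identity functor is a direct summand of both $\Phi_\KC\circ\Phi_{\KC_R}$ and $\Phi_{\KC_R}\circ\Phi_\KC$.
In particular, $\Phi_\KC$ is faithful.
\end{lem}

\begin{proof}
The form $\Omega$ corresponds to a generator $\mu$ of the Hochschild homology group
\[
\mathrm{HH}_n(X)=\Hom(\Delta_*\omega_X^{-1},\OC_\Delta).
\]
As $\Omega$ vanishes nowhere, $\mu$ is an isomorphism.
By the definition of the action of $\Phi_\KC$ on Hochschild homology (\cite{CW10}, \cite[Section~2.1]{MS09}), the image of $\mu$ is a composition
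\[
\Delta_*\omega_X^{-1}\longrightarrow\KC\circ\KC_R\longrightarrow\OC_\Delta,
\]
where $\KC\circ\KC_R$ is the kernel of $\Phi_\KC\circ\Phi_{\KC_R}$.
By \cite[Theorem~1.2]{MS09}, the actions of any Fourier--Mukai functor on $\mathrm{HH}_*(X)$ and on $H^*(X,\CB)$ agree under the Hochschild--Kostant--Rosenberg isomorphism twisted by $\sqrt{\td(X)}$.
The composition is therefore $\lambda(\KC)\mu$, which is an isomorphism.
Thus $\OC_\Delta$ is a direct summand of $\KC\circ\KC_R$.

We have $\ch_n(\KC_R)=s^*\ch_n(\KC)$, and this class is real.
Hence \eqref{eq:lambda} gives $\lambda(\KC_R)=\overline{\lambda(\KC)}\neq0$.
The first part, applied to $\KC_R$, gives the other splitting.
\end{proof}

\subsection{Filtering a kernel}

\begin{setup}\label{setup:heart}
Let $\AC$ be a noetherian heart of a bounded t-structure on $D^b(X)$, and let $\At$ be as in Theorem~\ref{thm:AP}.
Let $\GC$ be a class of objects of $\AC$, closed under isomorphism, such that every nonzero object of $\AC$ has a nonzero subobject in $\GC$.
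\end{setup}

Since $\AC$ is noetherian, every object of $\AC$ then has a finite filtration with factors in $\GC$.

\begin{prop}\label{prop:devissage}
In Setup~\ref{setup:heart}, there exist $G\in\GC$, $k\in\ZZ$, and an epimorphism $L^k\boxtimes G\twoheadrightarrow\KC$ in $\At$ with $\lambda(\KC)\neq0$.
\end{prop}

\begin{proof}
Call an object of $\At$ \emph{elementary} if it is a quotient of $L^k\boxtimes G$ for some $k\in\ZZ$ and $G\in\GC$.
We first show that every nonzero $\KC\in\At$ has a nonzero elementary subobject.

Some fiber $\KC_x$ is nonzero.
By Lemma~\ref{lem:resolution}, $\Phi_\KC(L^m)\neq0$ for arbitrarily large $m$.
Choose such an $m$ with $F\coloneqq\Phi_\KC(L^m)\in\AC$.
Under \eqref{eq:adjunction}, the identity of $F$ gives a nonzero morphism $u\colon L^{-m}\boxtimes F\to\KC$.
Take a filtration $0=F_0\subset\cdots\subset F_r=F$ with factors in $\GC$, and let $i$ be minimal such that $u$ is nonzero on $L^{-m}\boxtimes F_i$.
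Then $u$ induces a nonzero morphism
\[
L^{-m}\boxtimes(F_i/F_{i-1})\longrightarrow\KC,
\]
and its image is elementary.

Since $\At$ is noetherian, every object of $\At$ has a finite filtration with elementary factors.
Apply this to the finitely many nonzero $\At$-cohomology objects of $\OC_\Delta$.
By additivity, $1=\lambda(\OC_\Delta)$ is a signed sum of values of $\lambda$ on elementary objects.
One of these values is nonzero.
\end{proof}

\begin{cor}\label{cor:subquotient}
Let $G$ and $\KC$ be as in Proposition~\ref{prop:devissage}.
\begin{enumerate}
\item Every $E\in D^b(X)$ is a direct summand of $\Phi_\KC(C^\bullet)$ for a bounded complex of vector bundles $C^\bullet$ such that each $\Phi_\KC(C^i)$ lies in $\AC$ and is a quotient of a finite direct sum of copies of $G$.
\item Every object of $\AC$ is a subquotient of $G^{\oplus r}$ for some $r$.
\end{enumerate}
\end{cor}

\begin{proof}
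There is $m_0$ such that, for $m\geq m_0$, the object $\Phi_\KC(L^m)$ is a quotient of $H^0(X,L^{k+m})\otimes G$ in $\AC$.
By Lemma~\ref{lem:splitting}, $E$ is a summand of $\Phi_\KC(\Phi_{\KC_R}(E))$.
Applying Lemma~\ref{lem:resolution} to $\Phi_{\KC_R}(E)$ and $m_0$ proves (1).
If $E\in\AC$, then $E$ is a summand of $H^0_\AC(\Phi_\KC(C^\bullet))$.
Thus (2) follows from Lemma~\ref{lem:convolution}.
\end{proof}

\section{Stability conditions at a rational phase}\label{sec:rational}

By rotating the central charge and relabeling the phases, we may move any rational phase to $1$.

\begin{setup}\label{setup:rational}
Let $\sigma=(Z,\PC)\in\Stab(X)$ be such that $\theta\coloneqq\Im Z$ has discrete image, and put $\AC\coloneqq\PC((0,1])$.
We call the objects of
\[
\PC(1)=\{E\in\AC\mid\theta(E)=0\}
\]
\emph{torsion}.
Since $\theta\geq0$ on $\AC$, they form a Serre subcategory.
Put $\Ab\coloneqq\AC/\PC(1)$.
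\end{setup}

\subsection{Critical objects}

\begin{dfn}
An object $G\in\AC$ is \emph{critical} if it is not torsion, but $G/G'$ is torsion for every nonzero subobject $G'\subset G$.
\end{dfn}

\begin{lem}\label{lem:critical}
In Setup~\ref{setup:rational}, the following hold:
\begin{enumerate}
\item $\AC$ is noetherian.
\item Every nonzero object of $\AC$ has a nonzero subobject that is torsion or critical.
\item Every nonzero subobject of a critical object is critical.
A critical object is $\sigma$-semistable, and its image in $\Ab$ is simple.
\item $\theta\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1): This is well known; compare \cite[Proposition~5.0.1]{AP06}.
Along a chain $E_1\subset E_2\subset\cdots\subset E$, the function $\theta$ is constant from some index $j$ on.
For $i\geq j$, the object $E_i/E_j$ is a torsion subobject of $E/E_j$.
It is contained in the Harder--Narasimhan factor of $E/E_j$ of phase $1$, which has finite length.
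Hence the chain stabilizes.

(2): Among the nonzero subobjects, choose one with minimal $\theta$.
If it is not torsion, then it is critical.

(3): Let $G$ be critical and $0\neq G'\subset G$.
Then $\theta(G')=\theta(G)>0$, and $Z(G')-Z(G)=-Z(G/G')\in\RB_{\geq0}$.
The first relation shows that $G'$ is critical and that $G$ is simple in $\Ab$.
The second shows that the argument of $Z(G')$ is at most that of $Z(G)$.

(4): If $\theta=0$, then $\AC=\PC(1)$ has finite length.
Apply Corollary~\ref{cor:subquotient}(2) with $\GC$ the class of simple objects.
It shows that $\AC$ has only one simple object, so $K_0(X)$ is cyclic.
This is impossible, because $[\OC_X]$ and $[\OC_x]$ are linearly independent.
\end{proof}

\subsection{The generic point of the heart}

\begin{thm}\label{thm:generic point}
In Setup~\ref{setup:rational}, the category $\Ab$ has a simple object $S$ such that every object is a finite direct sum of copies of $S$.
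Thus $\Ab\simeq\vect Q$ for the division ring $Q\coloneqq\End_{\Ab}(S)$.
Moreover,
\[
\Ker\bigl(\theta\colon K_0(X)\to\RB\bigr)=\{[E]-[F]\mid E,F\in\PC(1)\}.
\]
\end{thm}

\begin{proof}
By Lemma~\ref{lem:critical}, Setup~\ref{setup:heart} holds with $\GC$ the class of objects that are torsion or critical.
Let $G\in\GC$ be given by Proposition~\ref{prop:devissage}.
By Corollary~\ref{cor:subquotient}(2), every object of $\AC$ is a subquotient of some $G^{\oplus r}$.
Since $\theta\neq0$, the object $G$ is not torsion.
Hence it is critical, and its image $S\in\Ab$ is simple.
Every object of $\Ab$ is a subquotient of some $S^{\oplus r}$, which proves the first assertion.

We have $K_0(X)=K_0(\AC)$ and an exact sequence
\[
K_0(\PC(1))\longrightarrow K_0(\AC)\longrightarrow K_0(\Ab)=\ZZ[S]\longrightarrow0.
\]
The function $\theta$ factors through $\ZZ[S]$ and is injective on it.
So $\Ker\theta$ is the image of $K_0(\PC(1))$.
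\end{proof}

Let $\langle\PC(1)\rangle$ be the triangulated subcategory generated by $\PC(1)$.
It consists of the objects whose $\AC$-cohomology is torsion.
Because $\PC(1)$ is a Serre subcategory of $\AC$, the Verdier quotient $\Db\coloneqq D^b(X)/\langle\PC(1)\rangle$ has a bounded t-structure with heart $\Ab$, and the quotient functor is t-exact; see \cite[Proposition~2.20]{AGH19}.
A semisimple heart may still have nonzero higher extensions in the ambient category.
We now show that this does not happen here.

\begin{thm}\label{thm:derived quotient}
We have $\Hom_{\Db}(S,S[j])=0$ for all $j\neq0$.
Consequently, $\Db\simeq D^b(\vect Q)$.
\end{thm}

\begin{proof}
Call $Y\in\Db$ \emph{split} if $Y\cong\bigoplus_iH^i(Y)[-i]$.
Let $\KC$ be the kernel that accompanies $G$ in the proof of Theorem~\ref{thm:generic point}, and let $C^\bullet$ be a complex as in Corollary~\ref{cor:subquotient}(1).
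We show by descending induction on $i$ that the image of $Y_i=\Phi_\KC(C^{\geq i})$ in $\Db$ is split.

Suppose that $Y_{i+1}\cong\bigoplus_{l\geq i+1}H^l[-l]$ with $H^l\in\Ab$.
Negative extensions between objects of $\Ab$ vanish.
Hence the first map of \eqref{eq:postnikov} has only one component, given by a morphism $u\colon\Phi_\KC(C^i)\to H^{i+1}$ in $\Ab$.
Since $\Ab$ is semisimple, the cone of $u$ is $\Ker(u)[1]\oplus\Coker(u)$.
Thus $Y_i$ is split.

By Corollary~\ref{cor:subquotient}(1), every object $Y\in\Db$ is therefore a direct summand of a split object.
The connecting morphism $\tau_{\geq0}Y\to(\tau_{\leq-1}Y)[1]$ is natural in $Y$ and vanishes on split objects.
So it vanishes for all $Y$.

For $j\geq2$, any morphism $f\colon S\to S[j]$ is such a connecting morphism, because the triangle
\[
S[j-1]\longrightarrow Y\longrightarrow S\xrightarrow{\ f\ }S[j]
\]
is the truncation triangle of $Y$.
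Hence $f=0$.
For $j=1$, the vanishing is the semisimplicity of $\Ab$, and for $j<0$ it holds in every heart.
\end{proof}

\begin{cor}\label{cor:nonempty}
In Setup~\ref{setup:rational}, let $\Lambda\subset\Knum(X)$ be the kernel of $\theta$, a sublattice of corank one.
\begin{enumerate}
\item There are $v_0\in\Lambda$ and a convex cone $C\subset\Lambda_\RB$ with nonempty interior such that every nonzero $v\in\Lambda\cap(v_0+C)$ is the class of a $\sigma$-semistable object of phase $1$.
\item If $n=3$, there are $\sigma$-stable objects $E,F$ of phase $1$ with $\chi(E,F)\neq0$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:generic point}, $\Lambda$ is generated by the classes $v_1,\ldots,v_r$ of finitely many stable objects of phase $1$.

(1): Put $C\coloneqq\sum_i\RB_{\geq0}v_i$.
Choose an integer $N\geq0$ such that each of the finitely many lattice points of $\sum_i[0,1]v_i$ is an integral combination of the $v_i$ with coefficients $\geq-N$.
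Put $v_0\coloneqq N\sum_iv_i$.
Every lattice point of $v_0+C$ is then a combination of the $v_i$ with nonnegative integer coefficients, and we take the corresponding direct sum.

(2): The Euler form on $\Knum(X)_\QB$ is skew-symmetric and nondegenerate.
This space has dimension at least four, since the Hilbert polynomials of sheaves on $X$ have all degrees from $0$ to $3$.
Hence no hyperplane is isotropic, and $\chi(v_i,v_j)\neq0$ for some $i,j$.
\end{proof}

\subsection{A family of semistable objects}

The following theorem contains Theorem~\ref{introthm:retract}.
We keep track of a critical object for use in Section~\ref{sec:interval}.

\begin{thm}\label{thm:retract}
In Setup~\ref{setup:rational}, let $G_0$ be a critical object.
There exist a nonzero subobject $G\subset G_0$ and a kernel $\KC\in\At$ such that:
\begin{enumerate}
\item the identity functor is a direct summand of both $\Phi_{\KC_R}\circ\Phi_\KC$ and $\Phi_\KC\circ\Phi_{\KC_R}$;
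\item for a Zariski dense set of points $x\in X$, the fiber $\KC_x$ is a nonzero torsion quotient of $G$ in $\AC$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $G_1$ be any critical object.
By Theorem~\ref{thm:generic point}, $G_1$ and $G_0$ are isomorphic in $\Ab$.
Since $G_0$ has no nonzero torsion subobject, an isomorphism is represented by a morphism $G_1'\to G_0$ from a nonzero subobject $G_1'\subset G_1$.
Its kernel is a torsion subobject of $G_1$, so it is zero.
Thus $G_1$ contains a copy of a nonzero subobject of $G_0$.

By Lemma~\ref{lem:critical}(2), Setup~\ref{setup:heart} therefore holds with $\GC$ the class of objects that are torsion or isomorphic to a subobject of $G_0$.
Proposition~\ref{prop:devissage} gives $G\in\GC$ and an exact sequence
\[
0\longrightarrow\NC\longrightarrow L^k\boxtimes G\longrightarrow\KC\longrightarrow0
\]
in $\At$ with $\lambda(\KC)\neq0$.
By Corollary~\ref{cor:subquotient}(2) and $\theta\neq0$, the object $G$ is not torsion.
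So we may regard it as a nonzero subobject of $G_0$.
Assertion (1) is Lemma~\ref{lem:splitting}.

Since $\lambda(L^k\boxtimes G)=0$, we have $\NC\neq0$.
As in the proof of Proposition~\ref{prop:devissage}, there is a nonzero morphism $L^j\boxtimes F\to\NC$ for some $j\in\ZZ$ and $F\in\AC$.
Composing it with the inclusion of $\NC$ gives a nonzero element
\[
f\in\Hom(L^j\boxtimes F,L^k\boxtimes G)\cong H^0(X,L^{k-j})\otimes\Hom(F,G).
\]
The other K\"unneth summands vanish because $\Hom(F,G[-i])=0$ for $i>0$.
Hence the fiber $f_x\colon F\to G$ is nonzero for $x$ in a nonempty open subset $U\subset X$.

By Theorem~\ref{thm:AP}(2), the points $x\in U$ with $\KC_x\in\AC$ are Zariski dense.
Fix such a point and consider the triangle $\NC_x\to G\to\KC_x$.
By Lemmas~\ref{lem:resolution} and~\ref{lem:convolution}, we have $H^i_\AC(\NC_x)=0$ for $i>0$.
So $G\to\KC_x$ is an epimorphism in $\AC$.
Its kernel contains the image of $f_x$, which is nonzero.
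Since $G$ is critical, $\KC_x$ is torsion.
Finally, $\KC_x\neq0$ because $\Phi_\KC$ is faithful.
\end{proof}

Critical objects exist by Lemma~\ref{lem:critical}.
Thus Theorem~\ref{introthm:retract} follows with $\Phi=\Phi_\KC$.
Its last assertion is the faithfulness of $\Phi$ on $\Ext^1(\OC_x,\OC_x)=T_xX$.

\begin{rem}\label{rem:sharp}
One cannot require $\Phi$ to be an equivalence.
Let $X$ be a K3 surface with $\Pic(X)=\ZZ H$ and $H$ ample.
Consider the stability condition of \cite{Bri08} whose central charge is the Mukai pairing with $\exp(\sqrt{-2}\,H)$.
For a Mukai vector $v=(r,cH,s)$, we have $\Re Z(v)=rH^2-s$, so $1/2$ is a rational phase.
A nonzero $v$ with $\Re Z(v)=0$ has $v^2=(c^2-2r^2)H^2\neq0$.
Hence no equivalence sends a skyscraper sheaf to an object of phase $1/2$.

The Calabi--Yau hypothesis cannot be omitted either.
On $\PB^1$, take the heart generated by $\OC$ and $\OC(-1)[1]$, and give both objects the central charge $\sqrt{-1}$.
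Then $1$ is a rational phase, but there are no semistable objects with phase in $(1/2,3/2)$.
Theorems~\ref{introthm:retract}, \ref{introthm:generic}, and~\ref{introthm:interval}(1) all fail in this example.
\end{rem}

\section{Intervals of phases}\label{sec:interval}

\subsection{Generation and unique continuation}

At a rational phase, the heart can be rebuilt from the objects near the two ends of its range of phases.

\begin{prop}\label{prop:ends}
Let $\psi$ be a rational phase of $(Z,\PC)\in\Stab(X)$, and let $0<\epsilon<1$.
Then $\PC((\psi-1,\psi])$ is the extension closure of $\PC(\psi)$ and $\PC((\psi-1,\psi-1+\epsilon))$.
\end{prop}

\begin{proof}
We may assume that $\psi=1$ and use Setup~\ref{setup:rational}.
Every object of $\AC$ has a finite filtration with torsion or critical factors.
It is therefore enough to treat a critical object $G_0$.

By Theorem~\ref{thm:retract}(2), some nonzero subobject of $G_0$ has a nonzero torsion quotient.
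The kernel of this quotient is a nonzero proper subobject $G_1\subset G_0$, and it is again critical.
Repeating the argument gives an infinite chain $G_0\supsetneq G_1\supsetneq G_2\supsetneq\cdots$ of critical objects.

Let $c>0$ be a lower bound for $|Z|$ on semistable objects.
Each $G_i/G_{i+1}$ is a nonzero torsion object, so
\[
\Im Z(G_i)=\Im Z(G_0)>0
\quad\text{and}\quad
\Re Z(G_i)\geq\Re Z(G_0)+ic .
\]
The objects $G_i$ are semistable by Lemma~\ref{lem:critical}(3), and their phases tend to $0$.
For large $i$, the object $G_0$ is thus an extension of $G_0/G_i\in\PC(1)$ by $G_i\in\PC((0,\epsilon))$.
\end{proof}

\begin{thm}\label{thm:interval}
Let $\sigma=(Z,\PC)\in\Stab(X)$, and let $I\subset\RB$ be a nonempty open interval.
\begin{enumerate}
\item The smallest strictly full triangulated subcategory of $D^b(X)$ that contains the $\sigma$-stable objects with phases in $I$ is $D^b(X)$.
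\item If $(Z,\QC)\in\Stab(X)$ and $\PC(\phi)\subset\QC(\phi)$ for all $\phi\in I$, then $\QC=\PC$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $a\in I$ and $0<\delta<1/8$ with $(a-5\delta,a+5\delta)\subset I$.
Let $\sigma'=(Z',\PC')$ be given by Theorem~\ref{thm:Bridgeland}(1), and let $\psi$ be a rational phase of $\sigma'$ with $|\psi-a|<\delta$.
Then $(\psi-4\delta,\psi+4\delta)\subset I$.
Put $\AC'\coloneqq\PC'((\psi-1,\psi])$.
Apply Proposition~\ref{prop:ends} to $\sigma'$ with $\epsilon=\delta$.
Since $d(\PC,\PC')<\delta$, it shows that $\AC'$ is contained in the extension closure of
\begin{equation}\label{eq:two ends}
\PC((\psi-\delta,\psi+\delta))
\quad\text{and}\quad
\PC((\psi-\delta,\psi+2\delta))[-1].
\end{equation}

(1): Both intervals in \eqref{eq:two ends} lie in $I$, and $\AC'$ is the heart of a bounded t-structure.
The assertion follows.

(2): The hypothesis and \eqref{eq:two ends} give
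\[
\AC'\subset\QC((\psi-1-\delta,\psi+\delta)).
\]
Let $\phi\in\RB$.
After adding an integer, we may assume that either $|\phi-\psi|<3\delta$ or $\psi-1+3\delta\leq\phi\leq\psi-3\delta$.
In the first case $\phi\in I$, so $\PC(\phi)\subset\QC(\phi)$.
In the second case $\PC(\phi)\subset\AC'$, and hence
\[
\PC(\phi)\subset\QC([\phi-1+2\delta,\phi+1-2\delta]).
\]
By \eqref{eq:distance}, $d(\PC,\QC)\leq1-2\delta$.
Theorem~\ref{thm:Bridgeland}(2) now gives $\QC=\PC$.
\end{proof}

\subsection{Numerically trivial symmetries}

In \cite{Nor26,OY26}, components are separated by means of symmetries that act trivially on $\Knum(X)$.
These are autoequivalences of $D^b(X)$, possibly semilinear with respect to a field automorphism.
Whether such a symmetry fixes a stability condition can be tested on any interval.

\begin{cor}\label{cor:symmetry}
Let $g$ be an exact autoequivalence of $D^b(X)$, possibly semilinear, that acts trivially on $\Knum(X)$.
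Let $\sigma=(Z,\PC)\in\Stab(X)$ satisfy $g\sigma\neq\sigma$.
Then the phases $\phi$ for which some stable $E\in\PC(\phi)$ has $g(E)\notin\PC(\phi)$ are dense in $\RB$.
\end{cor}

\begin{proof}
Otherwise $g\PC(\phi)\subset\PC(\phi)$ for all $\phi$ in some nonempty open interval.
Since $g\sigma=(Z,g\PC)$, Theorem~\ref{thm:interval}(2) gives $g\sigma=\sigma$.
\end{proof}

For example, let $\ell_1,\ell_2$ be distinct lines on a general quintic threefold, and put $g=T_{\OC_{\ell_1}(-1)}\circ T_{\OC_{\ell_2}(-1)}^{-1}$.
By \cite[Sections~2 and~5]{OY26}, the autoequivalence $g$ acts trivially on $\Knum(X)$, and no nonzero power of it preserves the distinguished component.
Corollary~\ref{cor:symmetry} thus applies to every such power and to every $\sigma$ in that component.

\section{Boundedness on Calabi--Yau threefolds}\label{sec:bounded}

\begin{setup}\label{setup:bounded}
Let $\sigma=(Z,\PC)\in\Stab(X)$ be such that $Z$ takes values in $\QB+\sqrt{-1}\QB$.
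Assume that for each $v\in\Knum(X)$, there is a number $e(v)$ with $\ext^1(E,E)\leq e(v)$ for all $\sigma$-stable objects $E$ of class $v$.
\end{setup}

\subsection{Phase differences less than one}

The next lemma holds in every dimension.
Its proof is that of \cite[Lemmas~3.5--3.7]{Ouc26}, with $e(v)$ in place of the formula $\ext^1(E,E)=v^2+2$ on a K3 surface.
We include the argument because those lemmas are stated only for twisted K3 surfaces.

\begin{lem}\label{lem:short range}
In Setup~\ref{setup:bounded}, let $u,w\in\Knum(X)$.
Then $\hom(E,F)$ is bounded on the pairs of $\sigma$-stable objects $E,F$ of classes $u,w$ with $0<\phi(F)-\phi(E)<1$.
\end{lem}

\begin{proof}
Put $\Delta(u,w)\coloneqq\Im(\overline{Z(u)}Z(w))$.
This function has discrete image and is positive on the pairs under consideration, so we may argue by induction on it.
Let $(E,F)$ be such a pair with $\Hom(E,F)\neq0$.

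For $0\neq f\colon E\to F$, the cone $C_f$ is a nonsplit extension of $E[1]$ by $F$ in the heart $\PC((\phi(E),\phi(E)+1])$.
A stable subobject of $C_f$ of phase $\phi(E)+1$ would map isomorphically onto $E[1]$ and split the extension.
Hence the stable factors $A_1,\ldots,A_r$ of $C_f$ have phases in $[\phi(F),\phi(E)+1)$.
Their central charges lie in the strictly convex cone spanned by $Z(w)$ and $-Z(u)$, and they add up to $Z(w-u)$.
By the support property, there are only finitely many possibilities for $r$ and for the classes $[A_i]$, depending only on $u$ and $w$.
Moreover, the numbers $\Delta(u,[A_i])$ are positive and add up to $\Delta(u,w)$.

Suppose that some $C_f$ is not stable.
Then $r\geq2$, and the induction hypothesis bounds the right-hand side of
\[
\hom(E,F)\leq1+\hom(E,C_f)\leq1+\sum_{i=1}^r\hom(E,A_i).
\]

Suppose now that every $C_f$ is stable.
Let $P$ be the projective space of lines in $\Hom(E,F)$.
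The $C_f$ are the fibers of the cone $\CC$ of the tautological map $\OC_P(-1)\boxtimes E\to\OC_P\boxtimes F$.
They define a morphism from $P$ to the algebraic space of simple complexes without negative self-extensions \cite{Ina02,Lie06}.
The tangent space of the latter at $C_f$ is $\Ext^1(C_f,C_f)$.
It is enough to show that this morphism has finite fibers, for then $\hom(E,F)-1\leq e(w-u)$.

By stability, the locus where $C_f$ is isomorphic to a given fiber $C_0$ is defined by $\Hom(C_0,C_f)\neq0$, so it is closed.
If it is infinite, it receives a nonconstant map $\nu\colon\Gamma\to P$ from a smooth projective curve.
The one-dimensional spaces $\Hom(C_0,C_f)$ form a line bundle $M$ on $\Gamma$.
The evaluation map $M\boxtimes C_0\to\CC_\Gamma$ is an isomorphism on fibers, hence an isomorphism.
Pushing forward to $X$ gives
\[
\chi(M)(w-u)=\chi(\OC_\Gamma)\,w-\chi(\nu^*\OC_P(-1))\,u .
\]
The classes $u$ and $w$ are linearly independent, so $\chi(\OC_\Gamma)=\chi(\nu^*\OC_P(-1))$.
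This contradicts $\deg\nu^*\OC_P(1)>0$.
\end{proof}

\subsection{The boundedness criterion}

On a threefold, Lemma~\ref{lem:short range} gives no control over two stable objects of the same phase.
Their groups $\Ext^1$ and $\Ext^2$ enter the Euler characteristic with opposite signs.
Theorem~\ref{thm:interval} lets us avoid this case, because we can choose generators of $D^b(X)$ away from any finite set of phases.

\begin{thm}\label{thm:bounded}
In Setup~\ref{setup:bounded}, assume that $n=3$.
Let $\tau$ lie in the component of $\sigma$, and let $G\in D^b(X)$ and $R>0$.
Then $\hom(G,E)$ is bounded on the objects $E\in D^b(X)$ with $m_\tau(E)\leq R$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:Bridgeland}(3), we may assume that $\tau=\sigma$.
An object of mass at most $R$ has a bounded number of stable factors, each of mass at most $R$.
It is therefore enough to bound $\sum_j\ext^j(G,F)$ for stable objects $F$ with $|Z(F)|\leq R$.

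These objects lie in finitely many numerical classes, so their phases form a finite set modulo $\ZZ$.
Choose a nonempty open interval $I$ that contains none of these phases.
By Theorem~\ref{thm:interval}(1), $G$ is obtained by finitely many shifts and cones from stable objects with phases in $I$.
We may thus assume that $G$ is one of them.

After shifting $F$, we have $0<\phi(F)-\phi(G)<1$.
By stability and Serre duality, $\Ext^j(G,F)=0$ unless $j\in\{0,1,2\}$.
Lemma~\ref{lem:short range} bounds both $\hom(G,F)$ and $\ext^2(G,F)=\hom(F,G[1])$.
Finally,
\[
\ext^1(G,F)=\hom(G,F)+\ext^2(G,F)-\chi(G,F),
\]
and $\chi(G,F)$ takes only finitely many values.
\end{proof}

\end{document}
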